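\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\newcommand{\veps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{Batched approximate nearest neighbor search for all norms:\\ the threshold is 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the approximation factor at which brute force can be beaten when $n$ nearest neighbor
queries are posed together to $n$ points of an arbitrary $d$-dimensional normed space, given by an oracle.
Factor $3+\veps$ is attainable in time $n^2\poly(d)/2^{\Omega(\log^{1/8}n)}$, while factor $3-\veps$
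requires $\Omega(n^2)$ oracle calls even for $d=O(\log n)$.
For every $\beta>0$, a larger constant factor is attainable in time $n^2\poly(d)/2^{\log^{1-\beta}n}$.
\end{abstract}

\section{Introduction}

Given a set $P$ of $n$ points and a query $q$, the $c$-approximate nearest neighbor problem (ANN) asks for
a point of $P$ whose distance to $q$ is at most $c$ times the smallest possible. Often a whole set $Q$ of
$n$ queries is available at once, as when one computes a closest pair or a similarity join. This is the
{\em batched} problem. Brute force solves it with $n^2$ distance computations, and in a general metric
space $\Omega(n^2)$ are needed for any finite $c$, since a single short distance can be hidden among equal ones.

For particular norms much more is possible. In $\ell_1$ and $\ell_2$, any constant $c>1$ allows a polynomial
saving \cite{KOR98,HIM12}. In $\ell_\infty$, Indyk \cite{In01} obtained $c=O(\log\log d)$. For $\ell_p$ with
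$2<p<\infty$, Bartal and Gottlieb \cite{BG15} obtained $c=2^{O(p)}$ and $c=O(\log\log d\,\log^{1/p}n)$ via embeddings.
The broader question, posed for example in \cite{ANNRW17}, is what can be done in {\em every} norm.
John's theorem gives $c=O(\sqrt d)$. Andoni, Naor, Nikolov, Razenshteyn and Waingarten obtained $c=O(\log d)$ in
the cell-probe model \cite{ANNRW18a}, and $c=2^{O(\sqrt{\log d\log\log d})}$ with efficient queries after
preprocessing exponential in $d$ \cite{ANNRW18b}. All these factors grow with $p$ or $d$. We know of no earlier
algorithm, batched or not, that improves on brute force in all norms with a constant factor.

\paragraph{Our contribution.}
We give such an algorithm for batched queries, and find the best possible constant.
The norm is accessed through an oracle that returns the norm of a vector together with a norming functional.
For fixed $\veps,\beta\in(0,1)$ we prove the following.
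\begin{itemize}
\item In every norm, batched $(3+\veps)$-ANN can be solved in time $n^2\poly(d)/2^{\Omega(\log^{1/8}n)}$
(Theorem \ref{thm:three}).
\item Batched $(3-\veps)$-ANN requires $\Omega(n^2)$ oracle calls, already for $d=O(\log n)$
(Theorem \ref{thm:lower}). This bound is unconditional.
\item In every norm, batched $O(1/\beta^2)$-ANN can be solved in time $n^2\poly(d)/2^{\log^{1-\beta}n}$
(Theorem \ref{thm:const}).
\end{itemize}
Thus in dimension $\poly(\log n)$ only a constant factor can be saved below 3, while above 3 the saving exceeds every
polynomial in $d\log n$. The third result gives such a saving for all $d\le 2^{\log^{1-2\beta}n}$.
If only oracle calls are counted the threshold is sharper still: for a fixed distance, factor exactly 3 needs
just $O(n^{3/2})$ calls (Lemma \ref{lem:greedy}).

We do not embed the norm into a simpler one. In Section \ref{sec:proxy} we replace the points by nearby proxies
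that lie in a sequence of convex bodies. A query is either close to the next body, or is separated from it by a
functional which rules out most of $P$. This reduces the problem to clusters of constant radius.
In Section \ref{sec:three} we solve the problem inside a cluster. The main observation is that the norming
functionals of a few sampled pairs certify almost all distances above 3, because the pairs they fail to
certify cannot form a four-cycle.

Our results have two limitations. The savings in time are of the form $n^{o(1)}$, so we do not obtain
truly subquadratic time at a constant factor. We also need the queries in a batch, so we do not obtain an online
data structure.

\subsection{Related work}
The bounds of \cite{BG15} for $\ell_p$ have been improved to $O(p)$ \cite{ANNRW18a,KNT21} and $O(\log p)$
\cite{AS25} with query time $n^{\veps}$, and to $p^{O(1)+\log\log p}$ with query time $\poly(d\log n)$ \cite{KP26}.
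Symmetric norms admit factor $\poly(\log\log n)$ \cite{ANNRW17}. In $\ell_\infty$, factors below 3 are as hard as
partial match \cite{In01}, and the triangle inequality is a known obstacle to proving hardness beyond 3
\cite{Ru18,KS20}. Our lower bound uses the same distance pattern as that reduction.

Summing a polynomial over groups of points and evaluating the sums by fast matrix multiplication is due to
Valiant \cite{Va15}; see also \cite{KKK16,AWY15,ACW16}. Our polynomial in Section \ref{sec:three} adapts the
probabilistic polynomial for OR \cite{BRS91,Ta93} to inputs that are only approximately Boolean.
The four-cycle argument is modeled on the greedy spanner \cite{ADDJS93}. It is related to Matou\v{s}ek's embedding into
$\ell_\infty$ \cite{Ma96}, and to the recent work of White and Zhang \cite{WZ26} on $\ell_\infty$ of very high
dimension, where the factor 3 also appears. The ellipsoid step of Section \ref{sec:proxy} is inspired by Naor's
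average John theorem \cite{Na21} and uses Charikar's hyperplane hashing \cite{Ch02}. The landmark bodies are a
symmetric form of zonoid trimmed regions \cite{KM97}.

\subsection{Preliminaries}\label{sec:prelim}

\paragraph{Norms and oracles.}
We write $\|\cdot\|$ for the given norm and $|\cdot|$ for the Euclidean norm. A {\em functional} always means a
linear map $\phi:\R^d\to\R$ with $|\phi(v)|\le\|v\|$ for all $v$. Given $v$, the oracle returns $\|v\|$ and a
functional with $\phi(v)=\|v\|$. We denote by $\phi_{xq}$ the functional returned for $x-q$. We assume that
$$\|v\|\le |v|\le d^2\|v\|\quad\text{for all } v.$$
This is arranged once per norm by the standard rounding of its unit ball \cite{GLS88}.
For a compact convex set $C$, let $h_C(\phi)=\max_{y\in C}\phi(y)$.

We work on a real RAM, logarithms are to base 2, and $n$ is sufficiently large. We may assume $4\le d\le n$.
Running times are in expectation, and our ANN algorithms answer all queries correctly with probability $1-O(1/n)$.

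\paragraph{Tools.}
Coppersmith \cite{Co82} (see \cite{Wi14}) showed that an $N\times N^{0.1}$ matrix and an $N^{0.1}\times N$ matrix can
be multiplied in $N^2\poly(\log N)$ operations. Splitting into blocks of side $N=\rho^{10}$ gives:

\begin{fact}\label{fact:mm}
An $a\times\rho$ matrix and a $\rho\times b$ matrix can be multiplied in time $(ab+(a+b)\rho^{20})\poly(\log\rho)$.
\end{fact}

\begin{fact}[\cite{KST54}]\label{fact:c4}
A bipartite graph with $k$ vertices on each side and no four-cycle has at most $2k^{3/2}$ edges.
\end{fact}

\begin{fact}[see \cite{LLS01}]\label{fact:vc}
Draw $O(\delta^{-2}(d+\log n))$ independent uniform samples from a finite multiset in $\R^d$. With probability
$1-n^{-10}$, simultaneously for all $\phi$ and $h$, the fractions of points $y$ with $|\phi(y)|>h$ in the sample and
in the multiset differ by at most $\delta$.
\end{fact}

\section{Background: The near neighbor problem}\label{sec:background}

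Call $x\in P$ and $q\in Q$ {\em near} if $\|x-q\|\le1$. The batched {\em $c$-near neighbor problem} asks, for each
query that has a near point, to return a point within distance $c$ with probability at least $1-n^{-3}$.
Other distances are handled by scaling. The reduction from ANN is standard for data structures \cite{HIM12}.
We include a version for batches.

\begin{lemma}\label{lem:scales}
Suppose the $c$-near neighbor problem with $|P|,|Q|\le n$ can be solved in time
$(|P||Q|/\gamma+(|P|+|Q|)n^{0.9})\poly(d\log n)$. Then for fixed $\veps\in(0,1]$, batched $(1+\veps)^2c$-ANN can be
solved in time $(n^2/\gamma+n^{1.9})\poly(d\log n)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the inner product with a standard Gaussian vector, and let $\Delta=n^4d^2$. With probability $1-O(1/n)$,
every difference $v$ of two input points satisfies $\|v\|/\Delta\le|\pi(v)|\le\Delta\|v\|$. Sort $P$ by $\pi$.
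For each query let $y_q\in P$ minimize $\rho_q=|\pi(q-y_q)|$. If $\rho_q=0$ then $y_q=q$ and we are done.

For each power $r$ of $1+\veps$, let $Q_r$ consist of the queries with $r\in[\rho_q/\Delta,2\Delta\rho_q]$. Let $P_r$
consist of the endpoints of those gaps in the sorted list whose length lies in $(\veps r/(n\Delta),2\Delta r]$.
Solve the near neighbor problem for $P_r,Q_r$ at distance $(1+\veps)r$, and give each query the closest of its
answers and $y_q$. Every gap and every query takes part in $O(\log n)$ instances, so the time bound follows.

Let $x$ be the nearest neighbor of $q$, and let $r$ be the least power with $r\ge\|x-q\|$. Then $q\in Q_r$.
Cut the list at all gaps longer than $\veps r/(n\Delta)$. The piece containing $x$ has diameter at most $\veps r$ in
the norm, so all its points are within $(1+\veps)r$ of $q$. If one of its bounding gaps has length at most $2\Delta r$,
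the piece meets $P_r$. Otherwise it contains $y_q$, because $|\pi(x-y_q)|\le2|\pi(x-q)|\le2\Delta r$.
In both cases $q$ receives a point within $c(1+\veps)r$.
\end{proof}

\section{ANN for general norms via convex proxies}\label{sec:proxy}

In this section we reduce the near neighbor problem to clusters of constant radius.
Fix a constant $\beta\in(0,\frac18]$ and an integer $g$ with $d\log n\le g\le2^{\log^{1-5\beta}n}$, and set
$$t=\lceil\log^\beta n\rceil,\qquad \eta=2^{-16}t^{-4},\qquad m=g^{1/\eta}=n^{o(1)}.$$
The parameter $g$ is the saving we aim for. Work of $m^{O(1)}$ per point is negligible, and we call it {\em cheap}.

\subsection{Proxies and tests}

We use two kinds of convex bodies. An {\em ellipsoid} is a set $\{Au:|u|\le1\}$ for a matrix $A$. It has
{\em width} at most $w$ if all its points have norm at most $w$. For a probability measure $\Lambda$ on a finite list of
vectors, called {\em landmarks}, and for $\tau\ge1$, let
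$$Z(\Lambda,\tau)=\Big\{\sum_y a(y)\,y\ :\ \sum_y|a(y)|\le1,\ \ |a(y)|\le\tau\Lambda(y)\text{ for all }y\Big\}.$$
A {\em landmark body} is a multiple $M\cdot Z(\Lambda,\tau)$. Its support function controls the tail of a functional:
\begin{equation}\label{eq:tail}
\Lambda\{y:|\phi(y)|>h\}<1/\tau,\qquad\text{where } h=h_{Z(\Lambda,\tau)}(\phi).
\end{equation}
Indeed, if this set $H$ had measure at least $1/\tau$, then the coefficients $a(y)=\sign(\phi(y))\Lambda(y)/\Lambda(H)$
on $H$ would be admissible and would give a value above $h$.

In all our bodies, the number of coefficients, the Euclidean norms of the matrices and landmarks, and the multiplier $M$
will be at most $g^{O(1)}$.

\begin{lemma}\label{lem:descent}
Given such a body $C$ and $w\in\R^d$, we can cheaply find a point $\tilde w\in C$, its coefficients, and a functional
$\phi$ with
$$\|w-\tilde w\|-1\ \le\ \phi(w)-h_C(\phi)\ \le\ \dist(w,C).$$
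\end{lemma}

\begin{proof}
The right inequality holds for every functional. Write $C=AU$, where $U$ is the set of admissible coefficients.
Euclidean projection onto $U$ takes a rescaling for an ellipsoid, and a sort for a landmark body. Let $\rho$ bound both
the Euclidean radius of $U$ and the operator norm of $A$, and let $T=\lceil\rho^4\rceil$. Starting from $u_1=0$, let
$\phi_i$ be the oracle's functional for $w-Au_i$, and let $u_{i+1}$ be the projection of $u_i+A^{\top}\phi_i/\sqrt T$.
As $|A^\top\phi_i|\le\rho$, the regret bound for projected gradient steps \cite{Zi03} gives
$\sum_{i\le T}\phi_i(Au-Au_i)\le\rho^2\sqrt T\le T$ for all $u\in U$. Let $\phi$ and $\tilde w$ be the averages of the
$\phi_i$ and the $Au_i$. Then for all $u\in U$,
$$\|w-\tilde w\|\le\frac1T\sum_i\phi_i(w-Au_i)\le\phi(w)-\phi(Au)+1.\qedhere$$
\end{proof}

A {\em state} consists of a set $V\subset P$, a center $z$, a slack $s$, a body $C$, and for each $x\in V$ a
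{\em proxy} $\tilde x\in C$, with known coefficients, such that $\|x-z-\tilde x\|\le s$. Passing to a subset of $V$
preserves this property.

A {\em step} chooses a new center $z'$ and a new body $C'$, and applies Lemma \ref{lem:descent} with $C'$ to $x-z'$ for
each $x\in V$, and to $q-z'$ for each query $q$. A point $x$ {\em advances} if the computed distance $\|w-\tilde w\|$ is
at most $s+5$. The advancing points form a new state, with center $z'$, slack $s+5$ and body $C'$. A query advances if
its computed distance is at most $s+3$. In that case every near $x\in V$ has $\dist(x-z',C')\le s+4$, and so it
advances too.

If $q$ does not advance, we call its functional $\phi$ its {\em test}. It satisfies $\phi(q-z')\ge h_{C'}(\phi)+s+2$.
Every near $x\in V$ has $\|q-z-\tilde x\|\le s+1$, and hence
\begin{equation}\label{eq:test}
\phi(z-z'+\tilde x)\ \ge\ h_{C'}(\phi)+1 .
\end{equation}
We will choose $C'$ so that many points of $V$ violate (\ref{eq:test}) and can be discarded in bulk.

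\subsection{Three kinds of step}

A {\em filter} for a step is a random family of $B$ subsets $V_1,\dots,V_B\subset V$, with $2\le B\le m$, together with
a rule that selects some of them given a test. Membership and selection must be cheap. For each fixed test we require:
\begin{itemize}
\item Size: The expected total size of the selected sets is at most $B^{-\eta}|V|$.
\item Recall: Each fixed $x\in V$ satisfying (\ref{eq:test}) lies in a selected set with probability at least $B^{-\eta/4}$.
\end{itemize}

\paragraph{The ellipsoid step.}
Let $C=\{Au:|u|\le1\}$ and $\tilde x=Au_x$, and let $\bar u$ be the mean of the $u_x$ over $V$. We take
$z'=z+A\bar u$ and $C'=C/t$.

\begin{lemma}\label{lem:ellipsoid}
The ellipsoid step has a filter.
\end{lemma}

\begin{proof}
If $A^\top\phi=0$ then no point satisfies (\ref{eq:test}), and we select nothing. Otherwise let
$f=A^\top\phi/|A^\top\phi|$, $w_x=(u_x-\bar u)/2$ and $\lambda=1/(2t)$. Then $|w_x|\le1$, and (\ref{eq:test}) implies
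$\ip{f,w_x}\ge\lambda$. The numbers $\ip{f,w_x}$ have mean zero over $V$ and are at least $-1$. So at least a fraction
$\frac{\lambda/4}{1+\lambda/4}\ge\frac1{10t}$ of them are at most $\lambda/4$.

Append a coordinate to each $w_x$ to make it a unit vector, and append a zero to $f$. Draw $b=2^{13}t^3$ standard
Gaussian vectors $\gamma_i$, and partition $V$ into $B=2^b$ classes according to the signs
$\sigma_i=\sign\ip{\gamma_i,w_x}$. Select a class if
$$Y:=\sqrt{\pi/2}\cdot\frac1b\sum_{i=1}^b\sigma_i\ip{\gamma_i,f}\ \ge\ \lambda/2 .$$
For fixed $x$, the variable $Y$ has mean $\ip{f,w_x}$ and variance at most $\pi/(2b)$. By Chebyshev's inequality it
deviates by $\lambda/4$ or more with probability at most $32\pi t^2/b\le\frac1{80t}$. So the recall is at least
$1-\frac1{80t}\ge2^{-1/(32t)}=B^{-\eta/4}$. The expected selected fraction is at most
$1-\frac1{11t}\le2^{-1/(8t)}=B^{-\eta}$.
\end{proof}

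The other two steps apply to a landmark body $C=M\cdot Z(\Lambda,\tau)$, where $M\ge\log^3n$, $\tau\le g^2$, and all
landmarks have norm at most $\log n$. Both keep $z'=z$. We write $\tilde x=\sum_y a_x(y)y$, where
$\sum_y|a_x(y)|\le M$ and $|a_x(y)|\le M\tau\Lambda(y)$.

\paragraph{The landmark step.}
This step applies when $\tau>M^5$, and it decreases $\tau$. The average of $|a_x(\cdot)|/M$ over $x\in V$ is a measure
of total mass at most 1. Let $\Lambda'$ be a probability measure on the same landmarks that dominates it. We take
$\tau'=\max\{\tau^{1/t},M^5\}$ and $C'=M\cdot Z(\Lambda',\tau')$.

\begin{lemma}\label{lem:landmark}
The landmark step has a filter.
\end{lemma}

\begin{proof}
Let $B=\lceil M^2\tau\rceil\le\tau^2\le m$. For each $i\le B$ independently, draw a landmark $y_i$ from $\Lambda$, and
put each $x$ in $V_i$ with probability $|a_x(y_i)|/(M\tau\Lambda(y_i))$. Given a test, let
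$h=h_{Z(\Lambda',\tau')}(\phi)$ and $H=\{y:|\phi(y)|>h\}$, and select $V_i$ if $y_i\in H$. Then
$$\Pr[x\in V_i\text{ and }V_i\text{ is selected}]=\frac1{M\tau}\sum_{y\in H}|a_x(y)|.$$
The average of this over $x$ is at most $\Lambda'(H)/\tau<1/(\tau\tau')$ by (\ref{eq:tail}). So the expected total
size of the selected sets, divided by $|V|$, is at most
$$\frac{2M^2}{\tau'}\le(\tau')^{-1/2}\le\tau^{-1/(2t)}\le B^{-1/(4t)}\le B^{-\eta}.$$
Now suppose $x$ satisfies (\ref{eq:test}), that is, $\phi(\tilde x)\ge Mh+1$. Landmarks outside $H$ contribute at most
$Mh$ to $\phi(\tilde x)$, so $\sum_{y\in H}|a_x(y)|\ge1/\log n$. Hence $x$ is missed with probability at most
$e^{-M/\log n}\le1/n$, and $1-1/n\ge2^{-\eta/4}\ge B^{-\eta/4}$.
\end{proof}

\paragraph{The product step.}
This step applies when $\tau\le M^5$ and $M>\log^3n$, and it decreases $M$. Let $\Lambda'$ be the uniform measure on a
sample of the proxies, drawn as in Fact \ref{fact:vc} with $\delta=g^{-2}$. We take $G=\max\{M^{1/t},\log^3n\}$ and
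$C'=G\cdot Z(\Lambda',g^2)$. This step has no filter. Instead, it disposes of the queries with tests all at once.

\begin{lemma}\label{lem:product}
Let $Q'$ be the set of queries that do not advance in a product step. We can compute for each $q\in Q'$ a list of points
of $V$, such that with probability $1-n^{-7}$ every list contains all points of $V$ near to its query and has length at
most $2|V|/g$. Apart from writing the lists, the time is $|V||Q'|\poly(\log n)/g+(|V|+|Q'|)m^{O(1)}$.
\end{lemma}

\begin{proof}
For a query with test $\phi$, let $h=h_{Z(\Lambda',g^2)}(\phi)$ and $\sigma=Gh+1$. A near point has
$\phi(\tilde x)\ge\sigma$ by (\ref{eq:test}). Call $x$ {\em exceptional} for this query if $|\phi(\tilde x)|>h$.
By (\ref{eq:tail}) and Fact \ref{fact:vc}, at most $2|V|/g^2$ points are exceptional.

We first reduce the dimension. Draw $D=\lceil M^{17}\rceil$ fresh landmarks $y_i$ from the old measure $\Lambda$, and let
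$$T(x,q)=\frac1D\sum_{i=1}^D\frac{a_x(y_i)}{\Lambda(y_i)}\,\phi(y_i).$$
This is the inner product of a vector in $\R^D$ depending on $x$ with one depending on $q$. Each term has mean
$\phi(\tilde x)$ and absolute value at most $M\tau\log n\le M^7$. By Hoeffding's inequality,
$|T(x,q)-\phi(\tilde x)|\le1/M\le1/G$ except with probability $2e^{-M/2}\le n^{-10}$. Assume this holds for all pairs.
Then $T\ge\sigma/2$ for near points, and $|T|\le\sigma/G$ for points that are not exceptional.

Let $k$ be the least even integer with $(G/2)^k>g$. Split $V$ into $\lceil|V|/g\rceil$ groups of at most $g$ points.
A query lists a group if the sum of $T(x,q)^k$ over that group is at least $(\sigma/2)^k$. Every group containing a near
point is listed. A group with no exceptional point has sum at most $g(\sigma/G)^k<(\sigma/2)^k$, and is not listed.
This bounds the length of the list.

Taking $k$-th tensor powers and adding them within groups, the sums become the entries of one matrix product with inner
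dimension $D^k$. Since $D\le M^{18}\le(G/2)^{36t}$ and $(G/2)^{k-2}\le g$, we have $D^k\le D^2g^{36t}=m^{O(1)}$.
The time bound follows from Fact \ref{fact:mm}.
\end{proof}

\subsection{The search tree}

\begin{lemma}\label{lem:cover}
Let $|P|,|Q|\le n$. In time $|P||Q|\poly(d\log n)/g+(|P|+|Q|)n^{o(1)}$ we can compute a list of pairs, and a family of
{\em clusters} $(P_i,Q_i)$ with $P_i\subset P$ and $Q_i\subset Q$, with the following properties.
\begin{itemize}
\item Radius: Each $P_i\cup Q_i$ lies in a known ball of radius $R=O(1/\beta^2)$.
\item Size: The list has expected length $O(|P||Q|/g)$. The expectation of $\sum_i|P_i||Q_i|$ is at most $|P||Q|$, and
$\sum_i(|P_i|+|Q_i|)\le(|P|+|Q|)n^{o(1)}$.
\item Recall: Each near pair is on the list or in some $P_i\times Q_i$ with probability at least $1/(4\sqrt g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Impose a randomly shifted grid of side $d^3$. A near pair has $\ell_1$ distance at most $d^{5/2}$, so it lies in a single
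cell with probability at least $\frac12$. We treat each cell containing both points and queries separately. Its points form
a state centered at the center of the cell, with slack 0 and body $\{d^4u:|u|\le1\}$.
From there, advancing points follow this schedule.
\begin{enumerate}
\item Apply ellipsoid steps until the width is at most 1. This takes $O(\log d)$ steps, after which all points are within
distance $O(\log d)$ of the center $z$.

\item Reset the slack to 0 and the proxies to $x-z$. They lie in $M\cdot Z(\Lambda,d)$, where $M=d^3\log^3n$ and $\Lambda$
is uniform on the standard basis. Apply a landmark step whenever $\tau>M^5$, and a product step otherwise. Stop when
$M=\log^3n$ and $\tau\le M^5$.

Since $t^{\lceil1/\beta\rceil}\ge\log n$, there are at most $\lceil1/\beta\rceil$ product steps, each followed by at most
$\lceil1/\beta\rceil$ landmark steps. So the slack stays $O(1/\beta^2)$. Hence all proxies, and so all landmarks, have
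norm $O(\log d+1/\beta^2)\le\log n$, as required.

\item Replace the body by the ellipsoid given by $Au=M\sum_y\sqrt{\tau\Lambda(y)}\,u(y)\,y$. It contains the proxies,
because $u_x(y)=a_x(y)/(M\sqrt{\tau\Lambda(y)})$ satisfies $|u_x|^2\le\sum_y|a_x(y)|/M\le1$. By Cauchy--Schwarz its width
is at most $M\sqrt\tau\log n\le\log^{12}n$. Apply $O(1/\beta)$ ellipsoid steps, until the width is at most 1.
\end{enumerate}
At the end of the schedule the slack is $s=O(1/\beta^2)$, and all points are within $s+1$ of the center.

We build a tree whose nodes $v$ are states, with point sets $V_v$. A node performs the step that is due in the schedule.
One child holds the advancing points. If the step has a filter, the node also has $B$ filter children. These hold the sets
$V_1,\dots,V_B$, with the same center, body, proxies and place in the schedule as their parent. Empty children are omitted,
and every node uses fresh randomness. The {\em weight} $W(v)$ is the product of the values $B$ over the filter edges above
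$v$. A node is a leaf if $W(v)\ge m$ or if the schedule has ended. Thus always $W(v)<m^2$.

A query starts at the root of its cell. If it advances, it moves to the advancing child. Otherwise it moves to all selected
filter children, or, in a product step, it stops and lists the pairs given by Lemma \ref{lem:product}. At a leaf with
$W(v)\ge m$, it lists all its pairs with $V_v$. At any other leaf, $V_v$ and the arriving queries within $s+2$ of the center
form a cluster. This gives the radius bound, and no near pair is lost by the restriction on queries.

\emph{Number of nodes.} Assign to $v$ the mass $2^{-\mathrm{depth}(v)}/W(v)$. The children of a node have total mass at
most its own. The depth is $O(\log d)+\log m$, so every mass is at least $m^{-O(1)}$, and each tree has $m^{O(1)}$ nodes.
This bounds $\sum_i(|P_i|+|Q_i|)$ and all the cheap work. It also shows that Lemma \ref{lem:product} fails at some node
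with probability at most $n^{-5}$. Such a failure contributes negligibly to the expectations below.

\emph{Size.} Fix a query, and let $v$ range over the nodes at which it stops. By the size property of filters and induction
from the leaves up,
$$\mathbb{E}\sum_v|V_v|\,W(v)^\eta\le|P|.$$
So the leaves with $W(v)\ge m$ contribute at most $|P|/m^\eta=|P|/g$ pairs in expectation. The clusters and product steps
at which the query stops have expected total size at most $|P|$. Summing over the queries and using
Lemma \ref{lem:product} gives the remaining size bounds and the running time.

\emph{Recall.} Fix a near pair $(x,q)$. Call it {\em found} if it is listed, or lies in a cluster, or
Lemma \ref{lem:product} fails somewhere. We claim that if $q$ reaches $v$ and $x\in V_v$, then the pair is found with
conditional probability at least $(W(v)/m^2)^{\eta/4}$. This is clear at a leaf, and at a product step where $q$ stops.
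If $q$ advances then so does $x$, and the weight is unchanged. Otherwise $x$ satisfies (\ref{eq:test}), and with probability
at least $B^{-\eta/4}$ the pair reaches a common child of weight $BW(v)$. The claim follows by induction. At the root it gives
$m^{-\eta/2}=1/\sqrt g$, so the recall is at least $\frac1{2\sqrt g}-n^{-5}$.
\end{proof}

\begin{corollary}\label{cor:const}
The $O(1/\beta^2)$-near neighbor problem can be solved in time
$$|P||Q|\poly(d\log n)/\sqrt g+(|P|+|Q|)n^{o(1)}.$$
\end{corollary}

\begin{proof}
Run Lemma \ref{lem:cover} independently $O(\sqrt g\log n)$ times. Evaluate all listed pairs, and in each cluster compare every
query with one point. Each query keeps the closest point it has seen.
\end{proof}

\begin{theorem}\label{thm:const}
For every fixed $\beta\in(0,1)$ and every norm on $\R^d$, batched $O(1/\beta^2)$-ANN can be solved in time
$n^2\poly(d)/2^{\log^{1-\beta}n}$.
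\end{theorem}

\begin{proof}
Let $g=\lfloor2^{\log^{1-5\beta/8}n}\rfloor$. If $d\log n>g$, then brute force meets the bound. Otherwise apply
Corollary \ref{cor:const} with $\beta/8$ in place of $\beta$, and then Lemma \ref{lem:scales} with $\veps=1$.
The saving $\sqrt g$ exceeds $2^{\log^{1-\beta}n}$ by more than any power of $\log n$.
\end{proof}

\section{ANN for general norms via norming functionals}\label{sec:three}

We now lower the factor to $3+\veps$. Once the functional $\phi_{xq}$ is known, it bounds every other distance from below.
We first show that a small number of functionals is enough, and then how to apply them to all pairs quickly.

\subsection{Four-cycles}

For any points $x,x',q,q'$ we have $x-q=(x-q')-(x'-q')+(x'-q)$, and so
\begin{equation}\label{eq:cycle}
\|x-q\|\ \le\ |\phi_{xq}(x-q')|+|\phi_{xq}(x'-q')|+|\phi_{xq}(x'-q)|.
\end{equation}
The simplest use of this inequality ignores running time.

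\begin{lemma}\label{lem:greedy}
The 3-near neighbor problem can be solved deterministically with $O(n^{3/2})$ oracle calls.
\end{lemma}

\begin{proof}
Maintain a set of functionals. While there are an unanswered query $q$ and a point $x$ with $|\phi(x-q)|\le1$ for all stored
$\phi$, call the oracle on $x-q$. If $\|x-q\|\le3$, answer $q$ with $x$. Otherwise store $\phi_{xq}$. A near pair is never
excluded, so the answers are correct. The pairs whose functionals are stored contain no four-cycle: if $(x,q)$ were the
earliest pair of one, then all three terms in (\ref{eq:cycle}) would be at most 1. Now apply Fact \ref{fact:c4}.
\end{proof}

For a fast algorithm we need functionals that are chosen in advance, and that depend on at most one point of the pair.
Fix $\veps\in(0,1]$, and call a pair {\em far} if $\|x-q\|>3+3\veps$. Draw independent uniform samples
$x_1,\dots,x_\ell$ from $P$ and $q_1,\dots,q_\ell$ from $Q$. The {\em witnesses} of a pair $(x,q)$ are the $\ell^2+2\ell$
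functionals $\phi_{x_iq_j}$, $\phi_{xq_j}$ and $\phi_{x_iq}$. The pair is {\em certified} if $|\phi(x-q)|>1+\veps$ for one of
its witnesses.

\begin{lemma}\label{lem:witness}
The expected number of far pairs that are not certified is at most $2|P||Q|/\sqrt\ell$.
\end{lemma}

\begin{proof}
Draw one more point $x_0$ and one more query $q_0$. Call an index pair $(i,j)\in\{0,\dots,\ell\}^2$ {\em bad} if $(x_i,q_j)$ is
far and $|\phi_{x_{i'}q_{j'}}(x_i-q_j)|\le1+\veps$ for all $(i',j')\ne(i,j)$. By (\ref{eq:cycle}), the bad pairs contain no
four-cycle, so there are at most $2(\ell+1)^{3/2}$ of them. By symmetry, all $(\ell+1)^2$ index pairs are equally likely to be
bad. Finally, $(0,0)$ is bad exactly when $(x_0,q_0)$ is far and not certified.
\end{proof}

\subsection{Near neighbor search via a probabilistic polynomial}

A pair is certified when at least one of many values is large. The next lemma expresses this by a polynomial of low degree.
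The usual construction isolates one large input by random sampling. Here some inputs may lie close to the threshold, so we also
choose the threshold at random.

\begin{lemma}\label{lem:or}
Fix $R\ge1$ and $\veps\in(0,1]$, and let $2\le J\le g^{O(1)}$. In time $g^{O(1)}$ we can sample a polynomial
$$F(\psi)=\prod_{i=1}^I\Big(1-\sum_{j\in S_i}f_i(\psi_j)\Big),$$
where $I=O(\log^2g)$, $S_i\subset[J]$, and each $f_i$ has degree $k=O(\log^5g)$, such that for each fixed $\psi\in[-2R,2R]^J$:
\begin{itemize}
\item If $\max_j\psi_j\le1$, then $F(\psi)\ge3/4$.
\item If $\max_j\psi_j>1+\veps$, then $|F(\psi)|\le1/(4g)$ with probability at least $1-g^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=\lceil\log J\rceil$, $I=64(L+2)\lceil\log g\rceil$ and $\zeta=J^{-I}/(4g)$. For $0\le h\le2L$ set
$\theta_h=1+\veps h/(2L)$. For $h<2L$, we need a polynomial that maps $[-2R,2R]$ into $[0,1]$, is at most $\zeta$ up to
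$\theta_h$, and is at least $1-\zeta$ from $\theta_{h+1}$ on. With $p(u)=(u+2R)/(4R)$, we take
$$u\ \mapsto\ \Pr\Big[\mathrm{Binomial}(k,p(u))\ge k\,p\big(\tfrac{\theta_h+\theta_{h+1}}2\big)\Big].$$
By Hoeffding's inequality, degree $k=O((RL/\veps)^2\log(1/\zeta))=O(\log^5g)$ suffices.

For each factor independently, choose $h\in\{0,\dots,2L-1\}$ and $e\in\{1,\dots,L+2\}$ uniformly. Let $f_i$ be the polynomial
for $h$, and put each index in $S_i$ independently with probability $2^{-e}$.

If $\max_j\psi_j\le1$, then every factor lies in $[1-J\zeta,1]$, and so $F\ge1-IJ\zeta\ge3/4$.

Suppose $\max_j\psi_j>1+\veps$, and let $N_h$ be the number of indices with $\psi_j>\theta_h$. Then
$J\ge N_0\ge\dots\ge N_{2L}\ge1$, so $N_h\le2N_{h+1}$ for at least half of the choices of $h$. For such an $h$, one choice of $e$
has $2N_h\le2^e<4N_h$. Given these choices, consider the event that $S_i$ contains exactly one index with $\psi_j>\theta_h$, and
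that this index has $\psi_j>\theta_{h+1}$. Its probability is at least
$$N_{h+1}2^{-e}(1-N_h2^{-e})\ge1/16,$$
and when it occurs the factor has absolute value at most $J\zeta$. So each factor is this small with probability at least
$1/(32(L+2))$, and some factor is this small with probability at least $1-g^{-2}$. Every factor has absolute value at most $J$,
so in that case $|F|\le J^I\zeta=1/(4g)$.
\end{proof}

\begin{lemma}\label{lem:bounded}
For fixed $R\ge1$ and $\veps\in(0,1]$ there is a constant $a>0$ such that the following holds for
$g=\lfloor2^{a\log^{1/8}n}\rfloor$ and $d\le g$. If $|P|,|Q|\le n$ and $P\cup Q$ lies in a ball of radius $R$, then the
$(3+3\veps)$-near neighbor problem can be solved without error in expected time
$$|P||Q|\poly(d\log n)/g+O((|P|+|Q|)\sqrt n).$$
\end{lemma}

\begin{proof}
Each query first evaluates its distance to $g^2$ random points of $P$, and is answered if one of them is not far. If a fraction
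$\alpha$ of the points are not far from a query, it remains unanswered with probability $(1-\alpha)^{g^2}$, and
$\alpha(1-\alpha)^{g^2}\le g^{-2}$. So the expected number of pairs that are not far and have an unanswered query is at most
$|P||Q|/g^2$.

Draw the samples of Lemma \ref{lem:witness} with $\ell=g^4$, and compute all witnesses. This takes $\ell$ oracle calls per point
and per query, and $\ell^2$ more. For a pair $(x,q)$, let $\psi(x,q)\in[-2R,2R]^J$ list the values $\pm\phi(x-q)$ over its
witnesses, so that $J=2(\ell^2+2\ell)$. Sample $F$ from Lemma \ref{lem:or}. Split $P$ into $\lceil|P|/g\rceil$ groups of at most
$g$ points. For each unanswered query and each group, compute the sum of $F(\psi(x,q))^2$ over the group. If the sum is at least
$1/2$, evaluate the distances from the query to all points of the group.

A near pair has $\max_j\psi_j\le1$, and so it contributes at least $9/16$ to its sum. Hence every near pair with an unanswered
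query is evaluated, and the algorithm is correct.

A sum of at least $1/2$ requires a pair with $|F|>1/(4g)$. Such a pair is either not far, or far and not certified, or certified
and missed by $F$. Among unanswered queries, the expected numbers of pairs of these three kinds are at most $1$, $2$ and $1$ times
$|P||Q|/g^2$. Each leads to at most $g$ evaluations, so there are at most $4|P||Q|/g$ evaluations in expectation.

It remains to compute the sums. Each witness depends on at most one of $x$ and $q$. If $\phi$ does not depend on $q$, we write
$\phi(x-q)=\ip{(\phi(x),-\phi),(1,q)}$. If it does not depend on $x$, we write $\phi(x-q)=\ip{(x,1),(\phi,-\phi(q))}$. So each
$\psi_j(x,q)$ is the inner product of a vector in $\R^{d+1}$ computed from $x$ and one computed from $q$. Under sums and products
of such functions, the dimensions add and multiply. Hence $F^2$ is an inner product of dimension
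$$\rho\le\big(J(k+2)(d+1)^k\big)^{2I}=2^{O(\log^8g)},$$
and each of its vectors can be computed in time $\rho\cdot g^{O(1)}$. For small enough $a$ we have $\rho\le n^{0.01}$. We add the
vectors within each group, and obtain all sums from one application of Fact \ref{fact:mm}.
\end{proof}

\begin{corollary}\label{cor:three}
Fix $\veps\in(0,1]$, and let $R$ be the radius in Lemma \ref{lem:cover} for $\beta=\frac18$. Let $g$ be as in
Lemma \ref{lem:bounded}, and suppose $d\log n\le g$. Then the $(3+3\veps)$-near neighbor problem can be solved in time
$$|P||Q|\poly(d\log n)/\sqrt g+O((|P|+|Q|)n^{0.9}).$$
\end{corollary}

\begin{proof}
Since $g\le2^{\log^{3/8}n}$, Lemma \ref{lem:cover} applies. Run it $O(\sqrt g\log n)$ times, so that each near pair is listed or
lies in a cluster with probability $1-n^{-3}$. Evaluate the listed pairs, and apply Lemma \ref{lem:bounded} to every cluster. The
time follows from the size bounds of Lemma \ref{lem:cover}.
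\end{proof}

\begin{theorem}\label{thm:three}
For every fixed $\veps>0$ and every norm on $\R^d$, batched $(3+\veps)$-ANN can be solved in time
$n^2\poly(d)/2^{\Omega(\log^{1/8}n)}$.
\end{theorem}

\begin{proof}
If $d\log n>g$, then brute force meets the bound. Otherwise Corollary \ref{cor:three} and Lemma \ref{lem:scales} give factor
$3(1+\veps)^3$ in the stated time, and we rescale $\veps$.
\end{proof}

\section{A lower bound for factors below 3}\label{sec:lower}

Below 3, it is possible for each norming functional to certify a single pair and no other, even in logarithmic dimension.

\begin{theorem}\label{thm:lower}
For every $\veps\in(0,1)$ there is a dimension $d=O(\veps^{-2}\log n)$ in which any randomized algorithm that solves batched
$(3-\veps)$-ANN for every norm with probability $2/3$ must make $\Omega(n^2)$ oracle calls.
\end{theorem}

\begin{proof}
Let $\delta=\veps/12$. By the choice of random signs, there are unit vectors $a_1,\dots,a_n$ in dimension $O(\delta^{-2}\log n)$
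with $|\ip{a_i,a_j}|\le\delta$ for all $i\ne j$. Define
$$x_i=(a_i,0,1),\qquad q_j=(0,-a_j,0),\qquad \chi_{ij}=\frac{(2a_i,2a_j,-1)}{1+4\delta}.$$
Then
$$\ip{\chi_{ij},x_{i'}-q_{j'}}=\frac{2\ip{a_i,a_{i'}}+2\ip{a_j,a_{j'}}-1}{1+4\delta}.$$
This exceeds $3-\veps$ when $(i',j')=(i,j)$, and has absolute value at most 1 otherwise.

Let $\|v\|_0$ be the maximum of $|v|/2$ and the $n^2$ terms $|\ip{\chi_{ij},v}|$. Let $\|v\|_{ij}$ be the same maximum with the
term $(i,j)$ deleted. All these norms lie between $|v|/2$ and $3|v|$, so after division by 3 they satisfy the assumption of
Section \ref{sec:prelim}. Under $\|\cdot\|_{ij}$, the point $x_i$ is within distance 1 of $q_j$, and every other point is at
distance more than $3-\veps$ from $q_j$. So $x_i$ is the only valid answer for $q_j$.

Let each oracle return the functional of the first term that attains the maximum, in a fixed order. The oracles for $\|\cdot\|_0$
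and $\|\cdot\|_{ij}$ then agree on $v$, unless the former uses the term $(i,j)$. Fix the random bits of an algorithm that makes at
most $T$ calls, and run it on $\|\cdot\|_0$. At most $T$ terms are used, and $n$ pairs are output. For every other pair $(i,j)$,
the run on $\|\cdot\|_{ij}$ is identical, and it answers $q_j$ wrongly. So for a uniformly random $(i,j)$, the algorithm succeeds
with probability at most $(T+n)/n^2$. A bound on the expected number of calls follows by Markov's inequality.
\end{proof}

\paragraph{Comment.}
Lemma \ref{lem:greedy} and Theorem \ref{thm:lower} show that the number of oracle calls for the near neighbor problem drops from
$\Theta(n^2)$ to $O(n^{3/2})$ exactly at factor 3. The gap between this polynomial saving and that of Theorem \ref{thm:three} is
therefore purely computational. Whether some constant factor can be achieved for all norms in time $n^{2-\Omega(1)}\poly(d)$
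remains open.

\end{document}
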